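# The Goulden–Jackson–Vakil formula for one-part double Hurwitz numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2003 Goulden, Jackson and Vakil conjectured an ELSV formula for one-part double Hurwitz numbers on an unknown moduli space of dimension $4g-3+n$. We construct such a space and prove the formula in every genus. The space is a proper irreducible Deligne–Mumford stack of Gorenstein curves with a differential. It compactifies the total space of the Hodge bundle, rather than the universal Picard variety that they proposed. We also show that, with the prescribed $\psi$-classes, the Picard variety cannot be dense in a solution, already in genus one.

## 1. Introduction

We work over $\mathbb C$. Fix $g\ge 0$ and $n\ge 1$ with $2g-2+n>0$. For positive integers $\beta=(\beta_1,\dots,\beta_n)$ put
$$b=\beta_1+\dots+\beta_n,\qquad r=2g-1+n .$$
The *one-part double Hurwitz number* $H_g(\beta)$ counts connected genus $g$ covers $f\colon C\to\mathbb P^1$ with one zero of order $b$, labelled poles of orders $\beta_i$, and $r$ further fixed simple branch points. Each cover has weight $1/|\mathrm{Aut}|$.

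### The conjecture

The ELSV formula [ELSV] expresses single Hurwitz numbers as Hodge integrals on $\overline{\mathcal M}_{g,n}$. Goulden, Jackson and Vakil [GJV, Conj. 3.5] conjectured the analogue
$$H_g(\beta)=r!\;b\int_{\overline{\mathrm{Pic}}_{g,n}}\frac{1-\Lambda_2+\Lambda_4-\dots+(-1)^g\Lambda_{2g}}{(1-\beta_1\psi_1)\cdots(1-\beta_n\psi_n)} .\tag{1}$$
The space and the classes were to be independent of $\beta$ and to have the following properties (see also [DL, §4.1]).

- **(P1)** The space has a possibly virtual fundamental class of dimension $4g-3+n$. It contains the universal Picard variety $\mathrm{Pic}_{g,n}\to\mathcal M_{g,n}$ as an open subset, on which this class is the usual one.
- **(P2)** Forgetting the last point is a flat morphism $\pi$ of relative dimension one. It has $n$ sections whose images are Cartier divisors $\Delta_i$. These maps are compatible with fundamental classes.
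- **(P3)** The $\psi_i$ are first Chern classes of line bundles which, over $\mathcal M_{g,n}$, are the pullbacks of the usual cotangent lines. They satisfy $\psi_i=\pi^*\psi_i+\Delta_i$ and $\psi_i\Delta_i=0$.
- **(P4)** The $\Lambda_{2k}$ pull back under $\pi$ and are the Chern classes of a self-dual bundle of rank $2g$.

They call the identification of the space with a compactified Picard variety "the most speculative part" of the conjecture.

### Previous results

In [GJV] the numbers $H_g(\beta)$ are computed by character theory, and the formula is checked in genus $0$ and $1$. Shadrin and Zvonkine [SZ] and Blot [Bl] related the conjectural intersection numbers to the KP and quantum KdV hierarchies. The search for an ELSV formula also motivates the work on double Hurwitz cycles by Bertram, Cavalieri and Markwig [BCM] and by Hampe [Ha].

Double Hurwitz numbers have been written as integrals of double ramification cycles [CM, CMR] and of Chiodo classes [BDKLM]. The closest result to (1) that I know is due to Do and Lewański [DL]. They give three formulas and note that none has all the required properties. In all these formulas either the space or the class replacing the numerator of (1) depends on $\beta$.

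### New results

A *curve* is connected, reduced and projective. It is *nodal at $z$* if $z$ is a smooth point or a node. For a pointed curve we write $\omega^{\log}=\omega(p_1+\dots+p_n)$.

**Definition.** Let $X_{g,n}$ be the reduced moduli stack of tuples $(C,p_1,\dots,p_n,\eta)$ such that:

1. $C$ is a smoothable Gorenstein curve of arithmetic genus $g$, the $p_i$ are distinct smooth points, and $\omega_C^{\log}$ is ample;
2. $\eta\in H^0(C,\omega_C)$, and $C$ is nodal at every point where $\eta$ vanishes.

The differential $\eta$ is not taken up to scale. Let $\psi_i$ be the cotangent line class at $p_i$, and let $\mathbb E$ be the Hodge bundle, with fibre $H^0(C,\omega_C)$.

**Theorem A.** *The stack $X_{g,n}$ is a proper integral Deligne–Mumford stack of dimension $4g-3+n$. It contains the total space of the Hodge bundle over $\overline{\mathcal M}_{g,n}$ as a dense open substack. Its universal curve is a morphism $\pi\colon X_{g,n+1}\to X_{g,n}$. Properties (P2) and (P3) hold, and $\pi^*\mathbb E=\mathbb E$.*

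**Theorem B.** *For all $g$, $n$ and $\beta$ as above,*
$$H_g(\beta)=r!\;b\int_{X_{g,n}}\frac{c(\mathbb E\oplus\mathbb E^\vee)}{(1-\beta_1\psi_1)\cdots(1-\beta_n\psi_n)} .$$

Thus (1) holds with $\Lambda_{2k}=(-1)^kc_{2k}(\mathbb E\oplus\mathbb E^\vee)$ and the ordinary fundamental class. This proves the conjecture with two changes.

The first is a sign in (P4): the alternating sum in (1) is itself the total Chern class of the self-dual bundle. The second is that the Hodge bundle replaces the Picard variety in (P1). Some change of this kind is forced if the space is to be irreducible.

**Proposition C.** *Let $\overline P$ be a proper integral Deligne–Mumford stack containing $\mathrm{Pic}_{1,1}$ as a dense open substack. Let $\psi_1$ be the class of a line bundle whose restriction to $\mathrm{Pic}_{1,1}$ is pulled back from $\mathcal M_{1,1}$. Then $\int_{\overline P}\psi_1^2\le 0$, whereas (1) requires the value $1/24$.*

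Double Hurwitz numbers with several parts over both $0$ and $\infty$ lie outside the conjecture and are not treated here.

**Example.** A point of $X_{1,1}$ is a cubic $y^2=x^3+a_4x+a_6$ with $\eta=a_1\,dx/y$. Condition 2 says that $(a_1,a_4,a_6)\neq0$. So $X_{1,1}$ is the weighted projective stack $\mathcal P(1,4,6)$, with $c_1(\mathbb E)=\psi_1$ and $\int\psi_1^2=1/24$. Mumford's relation $c(\mathbb E\oplus\mathbb E^\vee)=1$ fails because of the cuspidal cubic. Theorem B gives the known value
$$H_1(b)=2b\int\frac{1-\psi_1^2}{1-b\psi_1}=\frac{b^3-b}{12}.$$

### Method

We deform $X_{g,n+1}$ to a space of differentials with residues $(-\beta_1,\dots,-\beta_n,b)$. There, covers are the solutions of the *linear* equation $df=f\eta$. The integrand of Theorem B is the virtual Segre class of the cone of solutions, and we evaluate it with the branch map.

Computing a Hurwitz number as a Segre class is the strategy of [ELSV]. Our construction of the branch map is modelled on [FaP]. The idea of contracting subcurves so that a differential generates the dualizing sheaf appears in work of Battistella and Bozlee [BB] and of Chen and Chen [CC]; see also [CY]. Section 4 extends Knudsen's stabilization [Kn] to Gorenstein curves.

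We use intersection theory with rational coefficients [Fu, Vi].

## 2. The moduli stacks

Let $\mathfrak G_{g,n}$ be the stack of Gorenstein curves of genus $g$ with $n$ distinct smooth marked points and $\omega^{\log}$ ample. A line bundle of degree at least $2p_a(B)+1$ on every subcurve $B$ is very ample [CFHR, Thm. 1.1]. Since $p_a(B)\le g$, the bundle $(\omega^{\log})^{2g+2}$ is very ample. Its $H^1$ vanishes by Serre duality. The usual Hilbert scheme construction therefore shows that $\mathfrak G_{g,n}$ is an algebraic stack of finite type with affine diagonal.

Let $\mathfrak U_{g,n}\subset\mathfrak G_{g,n}$ be the reduced closure of $\mathcal M_{g,n}$. It is integral of dimension $3g-3+n$. Put $\mathsf R_n=\{x\in\mathbb A^n:\sum x_i=0\}$. Taking residues gives an exact sequence of vector bundles on $\mathfrak U_{g,n}$, compatible with base change:
$$0\to\mathbb E\to\pi_*\omega^{\log}\to\mathsf R_n\otimes\mathcal O\to0. \tag{2}$$
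Let $Y_{g,n}$ be the locus in the total space of $\pi_*\omega^{\log}$ defined by the condition

> **(N)** $C$ is nodal at every zero of $\eta\in H^0(C,\omega^{\log})$.

From now on, zeros of $\eta$ are its zeros as a section of $\omega^{\log}$. They may fill whole components. Condition (N) is open, because the zero locus and the non-nodal locus are closed in the universal curve.

By (2), the residue map $\mathrm{res}\colon Y_{g,n}\to\mathsf R_n$ is flat. Each fibre $Y_{g,n}(x)$ is a nonempty open substack of an affine bundle of rank $g$ over $\mathfrak U_{g,n}$. It is therefore integral of dimension $4g-3+n$. By definition,
$$X_{g,n}=Y_{g,n}(0).$$
The locus of nodal curves in $X_{g,n}$ is the total space of $\mathbb E$ over $\overline{\mathcal M}_{g,n}$.

**Lemma 2.1.** *The stack $Y_{g,n}$ is Deligne–Mumford.*

*Proof.* Suppose $(C,p,\eta)$ has an infinite automorphism group. Then the normalization of some component $B$ carries a nonzero vector field $\xi$ that preserves $\eta$ and vanishes over the marked and singular points.

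If $\eta|_B=0$, then $C$ is nodal along $B$, and $\deg\omega^{\log}|_B>0$ rules out such a field.

Otherwise Cartan's formula gives $d(\eta(\xi))=0$, so $\eta(\xi)$ is a nonzero constant. By ampleness $\eta$ has a zero $z\in B$, and $C$ is nodal at $z$. Hence $\xi$ pairs regularly with a generator of $\omega^{\log}$ at $z$. So $\eta(\xi)$ vanishes over $z$, a contradiction. ∎

We will use two standard facts [EGA, 6.3.1 and 5.10.5]. Let $C\to S$ be a flat family of curves, and let $F$ be a coherent sheaf on $C$ that is flat over $S$. For a point $z$ over $s\in S$,
$$\operatorname{depth}F_z=\operatorname{depth}\mathcal O_{S,s}+\operatorname{depth}(F|_{C_s})_z. \tag{3}$$
Also, $F=j_*j^*F$ if $F$ has depth at least $2$ along the complement of an open immersion $j$. Together these give the following.

> **(E)** If $S$ is reduced, local sections of a line bundle on $C$ extend uniquely across any closed subset that is finite over $S$ and misses the generic fibres.

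Apply (E) to the non-smooth locus of the universal curve over $\mathfrak U_{g,n}$. The identification of $\Omega^1_\pi$ with $\omega$ on the smooth locus extends to a map $\Omega^1_\pi\to\omega$. By base change, each of our families carries a derivation $d\colon\mathcal O_C\to\omega$.

## 3. Properness

**Theorem 3.1.** *The morphism $\mathrm{res}\colon Y_{g,n}\to\mathsf R_n$ is proper.*

*Proof.* We use the valuative criteria, in which the generic point may be assumed to lie in a given dense open substack [DM, 4.18–4.19; St, Tag 0CQL].

Let $R$ be a complete discrete valuation ring with algebraically closed residue field, uniformizer $t$ and fraction field $K$. Let $(C_K,p,\eta)$ be a smooth pointed curve with $\eta\ne0$ and all residues in $R$. We must show that it has at most one extension to $R$, and that it has one after a finite base change.

**Uniqueness.** Let $\mathcal C_1$ and $\mathcal C_2$ be extensions. They are normal, since their special fibres are reduced. We claim that
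$$H^0(\mathcal C_1,(\omega^{\log})^k)\subset H^0(\mathcal C_2,(\omega^{\log})^k)\qquad(k\ge0).$$
Take $\tau$ in the left side. Let $\mathcal O$ be the local ring of $\mathcal C_2$ at a generic point of its special fibre. It is a discrete valuation ring with uniformizer $t$. By normality it suffices to show that $\tau\in(\Omega^1_{\mathcal O/R})^{\otimes k}$. Since $\mathcal C_1$ is proper, $\mathcal O$ dominates the local ring of some point $z\in\mathcal C_1$.

If $\eta(z)\neq0$, then $\tau=u\eta^k$ with $u$ regular at $z$. Thus $u\in\mathcal O$. Since $\eta$ is regular on $\mathcal C_2$, the claim holds in this case.

If $\eta(z)=0$, the special fibre of $\mathcal C_1$ is nodal at $z$. On an étale neighbourhood of $z$, the sheaf $\omega^{\log}$ is then generated by $dw$ or by $dw/w$, for a nonzero regular function $w$. After an étale extension of $\mathcal O$, we can write $w=t^aw_0$ with $a\ge0$ and $w_0$ a unit. Both $dw$ and $dw/w=dw_0/w_0$ lie in $\Omega^1_{\mathcal O/R}$. This proves the claim.

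By symmetry the two graded rings are equal. Taking Proj extends the identity of $C_K$ to an isomorphism $\mathcal C_1\cong\mathcal C_2$. It respects the markings and $\eta$ by density.

**Existence.** By a *nodal model* we mean a model $\mathcal S$ of $C_K$ with reduced nodal special fibre, in which the $p_i$ extend to disjoint sections of the smooth locus. View $\eta$ as a rational section of $\omega^{\log}_{\mathcal S/R}$. Its polar divisor $\Pi$ is supported in the special fibre. Call $\mathcal S$ *good* if $\Pi$ is disjoint from the markings and from the divisor of zeros of $\eta$.

*Step 1: a good model exists after base change.* Let $\Sigma\subset C_K$ consist of the markings and the zeros of $\eta$. By semistable reduction, we may assume there is a regular nodal model in which $\Sigma$ extends to disjoint sections.

Near such a section $\{z=0\}$, the form $\eta$ is a unit times $t^az^m\,dz/z$, with $m\ge0$. If $m=0$, the section is a marking and $a$ is the valuation of the residue, so $a\ge0$. If $m>0$, blowing up $z=t=0$ replaces $a$ by $a+m$. So after finitely many blow-ups, no section of $\Sigma$ meets $\Pi$.

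Near a node $xy=t$, the form $\eta$ is a unit times $x^ay^{a'}dx/x$. Make a base change of degree $e$ and resolve minimally. The two branches are now the ends of a chain, along whose components $\eta$ has orders
$$aj+a'(e-j),\qquad 0\le j\le e.$$
Choose $e$ divisible by $a-a'$ at every node with $aa'<0$. Then each of these monotone sequences that changes sign takes the value $0$. The resulting model is good.

*Step 2: positivity.* Choose a good model $\mathcal S$ over $R$, not necessarily regular, with the fewest components in its special fibre. The divisor $\Pi$ is Cartier, because it is disjoint from the rest of the Cartier divisor of $\eta$. So $\eta$ is a section of the line bundle $L=\omega^{\log}_{\mathcal S/R}(\Pi)$, and it generates $L$ near $\Pi$. As $L$ has total degree $2g-2+n>0$, some component of the special fibre is not contained in $\Pi$.

We claim that $\deg L|_B>0$ for every such component $B$. Suppose not. Then $B$ is not the whole fibre, and
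$$\deg\omega^{\log}|_B\le-\Pi\cdot B\le0.$$
So $B$ is a smooth rational curve with one or two special points. Contracting it gives another nodal model.

If $B$ misses $\Pi$, the new model is good. If $B$ meets $\Pi$, the inequality forces $\deg\omega^{\log}|_B=-1$ and $\deg L|_B=0$. Then $B$ carries no marking. The section $\eta$ of $L$ is nonzero at $B\cap\Pi$, so it has no zero on $B$. Again the new model is good. Both cases contradict minimality.

*Step 3: contraction.* Over a henselian discrete valuation ring, any proper subset of the components of the special fibre of a normal proper flat relative curve can be contracted, and the result is normal and projective [BLR, §6.7, Prop. 4]. Let $c\colon\mathcal S\to\mathcal C$ contract the components of $\Pi$.

The normal surface $\mathcal C$ is Cohen–Macaulay. Its special fibre is generically reduced, hence reduced. The sheaf $\omega_{\mathcal C/R}$ is reflexive, and $\eta$ generates it on a punctured neighbourhood of the finite set $c(\Pi)$. Hence it is freely generated by $\eta$ along $c(\Pi)$.

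Away from $c(\Pi)$, the model $\mathcal C$ agrees with $\mathcal S$. So the special fibre is Gorenstein, the markings are distinct smooth points, and (N) holds. Finally $c^*\omega^{\log}_{\mathcal C/R}=L$, so $\omega^{\log}_{\mathcal C/R}$ is ample by Step 2. ∎

## 4. The universal curve

Let $\mathcal C_{g,n}\to X_{g,n}$ be the universal curve. It is proper and integral. We construct an isomorphism $\mathcal C_{g,n}\cong X_{g,n+1}$.

### 4.1. Stabilization

Let $S\to\mathcal C_{g,n}$ be an étale chart. It gives a family $(C\to S,p,\eta)$ with an extra section $s$, whose ideal we call $I$. We define a morphism $c\colon C'\to C$, and a lift $p_{n+1}$ of $s$, on two open subsets of $C$.

- Over the smooth locus we use Knudsen's construction [Kn, §2]. It blows up the intersections $s\cap p_i$, inserting a line that carries $p_i$ and $p_{n+1}$.
- Over the complement of the markings we set $C'=\operatorname{Proj}\operatorname{Sym}(I^\vee)$.

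On the overlap $I$ is invertible, and both constructions leave $C$ unchanged. So they glue. The first construction is classical, and we now analyse the second.

*Flatness.* Since $C/S$ is Gorenstein, duality gives $R\mathcal Hom(s_*\mathcal O_S,\mathcal O_C)=s_*s^*\omega^{-1}[-1]$. The same holds on each fibre. In particular $\mathcal Ext^1(I,\mathcal O)$ vanishes on the fibres, so $I^\vee$ commutes with base change [AK, 1.10]. We get an exact sequence
$$0\to\mathcal O_C\to I^\vee\to s_*s^*\omega^{-1}\to0. \tag{4}$$
The quotient in (4) defines the section $p_{n+1}$.

For $k\ge1$, multiplication by $1\in I^\vee$ gives a map $\operatorname{Sym}^{k-1}I^\vee\to\operatorname{Sym}^kI^\vee$ with cokernel $s_*s^*\omega^{-k}$. This map is injective over the generic points of the reduced scheme $S$. It is therefore injective if its source is $S$-flat. By induction every $\operatorname{Sym}^kI^\vee$ is $S$-flat, and hence so is $C'$.

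*Fibres.* Consider a closed fibre in which $s$ is a singular point, with local ring $(A,\mathfrak m)$. The ideal $\mathfrak m$ is not invertible, so $\mathfrak m^\vee\mathfrak m=\mathfrak m$. Hence $A'=\mathfrak m^\vee$ is a subring of the normalization of $A$. By (4), $A'=A+\mathbb Cu$ for some $u$.

Over $\operatorname{Spec}A$, the fibre of $C'$ is the subscheme of $\mathbb P^1_A$ with equations
$$aU=(au)V\qquad(a\in\mathfrak m),$$
and $p_{n+1}$ is the point $V=0$. Near this point $\mathfrak m\mathcal O\subset V\mathfrak m\mathcal O$, so $\mathfrak m\mathcal O=0$ by Nakayama's lemma. Thus $p_{n+1}$ is a smooth point.

The coordinate ring of the chart $V=1$ is spanned by $A$ and the powers of $U$. It embeds in $A'\times\mathbb C[U]$, by $U\mapsto u$ in the first factor and reduction modulo $\mathfrak m$ in the second. So the fibre is reduced. It is the union of the partial normalization $\operatorname{Spec}A'$ and a line, meeting in the length two scheme $\operatorname{Spec}A'/\mathfrak m$. Over a node, this is a line attached at two nodes.

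The map $A'\oplus\mathbb C\to A'/\mathfrak m$ is surjective with kernel $A$. By the Mayer–Vietoris sequence,
$$Rc_*\mathcal O_{C'}=\mathcal O_C\quad\text{on each fibre.}\tag{5}$$
In particular the fibres of $C'$ are connected of genus $g$.

*The dualizing sheaf.* We claim that
$$\omega_{C'/S}(p_1+\dots+p_n)=c^*\omega_{C/S}^{\log}.\tag{6}$$
Over the smooth locus of $C$ this is classical. Away from the markings, $c$ is an isomorphism over $S\setminus T$, where $T$ is the locus on which $s$ is a singular point. Formula (3), applied to $\mathcal C_{g,n}\to X_{g,n}$, shows that $S$ has depth at least $2$ along $T$. Both sides of (6) are $S$-flat, the left side because $C'/S$ is flat with Cohen–Macaulay fibres. By (3), both have depth at least $2$ over $T$. So their identification extends, which proves (6).

It follows that $C'/S$ is Gorenstein and that $\omega^{\log}_{C'/S}=(c^*\omega^{\log}_{C/S})(p_{n+1})$ is relatively ample. The form $c^*\eta$ has no residues at the markings. A non-nodal point of $C'$ lies over a non-nodal point of $C$, so $c^*\eta$ does not vanish there. As $S$ is reduced and the generic fibres are smooth, we obtain a morphism
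$$\Phi\colon\mathcal C_{g,n}\to X_{g,n+1}.$$
Its image is closed by Theorem 3.1 and contains all smooth curves. Hence $\Phi$ is surjective.

### 4.2. Contraction

Let $\pi'\colon C'\to S$ be the universal family on an étale chart of $X_{g,n+1}$, and put $M=\omega_{C'/S}(p_1+\dots+p_n)$. Since $\Phi$ is surjective, each fibre is the stabilization of a curve $C_s$ in $X_{g,n}$. By (5) and (6),
$$H^i(C'_s,M^k)=H^i(C_s,(\omega^{\log})^k).$$
So for large $k$, the algebra $\bigoplus_j\pi'_*M^{kj}$ is flat, commutes with base change, and is generated in degree one. Its Proj is a flat family $C\to S$ with fibres $C_s$. The natural map $c\colon C'\to C$ is fibrewise the map of §4.1.

The map $c$ is an isomorphism over the complement of a closed subset of $C$ that is finite over $S$ and misses the generic fibres. By (E), the differential descends to $C$. Together with the sections $c\circ p_1,\dots,c\circ p_{n+1}$, this defines a morphism
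$$\Gamma\colon X_{g,n+1}\to\mathcal C_{g,n}.$$
By (5) and (6), $\Gamma\circ\Phi\cong\mathrm{id}$.

An automorphism of $C'_s$ that preserves the markings and induces the identity on $C_s$ is the identity away from the inserted line. On that line it fixes pointwise a subscheme of length three, so it is trivial. Thus $\Gamma$ is representable. It is also separated, so its section $\Phi$ is a closed immersion. A surjective closed immersion into a reduced stack is an isomorphism.

### 4.3. Proof of Theorem A

The first two assertions follow from Sections 2 and 3. We have just identified $X_{g,n+1}$ with the universal curve, which gives (P2).

The relations in (P3) involve only Knudsen's blow-up near the markings, where the family is smooth. They hold by the same local computation as on $\overline{\mathcal M}_{g,n}$.

By (5), pullback by $c$ identifies the vector bundles $\mathbb E^\vee=R^1\pi_*\mathcal O$ of the families $C$ and $C'$. Hence $\pi^*\mathbb E=\mathbb E$. ∎

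## 5. Proof of Theorem B

On each of our spaces with at least $n$ markings, put
$$\Theta=\frac{c(\mathbb E)\,c(\mathbb E^\vee)}{\prod_{i=1}^n(1-\beta_i\psi_i)}.$$

### 5.1. Moving the residues

Property (P3) gives $\psi_i^k=\pi^*\psi_i^k+\Delta_i\,\pi^*\psi_i^{k-1}$ for $k\geq 1$, and the $\Delta_i$ are disjoint. This yields the string equation
$$\int_{X_{g,n+1}}\Theta=b\int_{X_{g,n}}\Theta.$$
Now let
$$Y=Y_{g,n+1}(-\beta_1,\dots,-\beta_n,b),\qquad \dim Y=4g-2+n.$$
The stacks $Y$ and $X_{g,n+1}$ are fibres of the proper flat morphism $\mathrm{res}$. The class $\Theta$ is built from Chern classes on its total space. By conservation of number,
$$\int_Y\Theta=b\int_{X_{g,n}}\Theta.\tag{7}$$
It remains to show that $\int_Y\Theta=H_g(\beta)/r!$.

### 5.2. The cone of solutions

Let $\pi\colon C\to Y$ be the universal curve. Write $q=p_{n+1}$ and $D=\sum_{i\le n}\beta_ip_i$. The formula $\nabla f=df-f\eta$ defines a $\pi^{-1}\mathcal O_Y$-linear map
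$$\nabla\colon\mathcal O(D-q)\to\omega(D).$$
At $q$, the zero of $f$ cancels the pole of $\eta$. Near $p_i$, write $f=z^{-\beta_i}u$ and $\eta=(-\beta_i/z+v)\,dz$. Then $\nabla f=z^{-\beta_i}(u'-uv)\,dz$, which has a pole of order at most $\beta_i$.

**Lemma 5.1.** *There is a map $\varphi\colon P\to W$ of vector bundles on $Y$, of ranks $b$ and $2g+b-1$, with the following properties.*

1. *After any base change, $\ker\varphi=\{f\in\pi_*\mathcal O(D-q):\nabla f=0\}$.*
2. *$c(W)/c(P)=\Theta$.*

*Proof.* Let $\mathcal A$ be the complex $[\mathcal O(-q)\xrightarrow{\nabla}\omega(D)]$ in degrees $0$ and $1$. Put
$$P=\pi_*(\mathcal O(D)/\mathcal O),\qquad W=R^1\pi_*\mathcal A.$$
On every fibre, $H^0(\mathcal O(-q))=0$ and $H^1(\omega(D))=0$. Also $R^1\pi_*\mathcal O(-q)=R^1\pi_*\mathcal O=\mathbb E^\vee$. So after any base change, $R^0\pi_*\mathcal A=0$ and there is an exact sequence
$$0\to\pi_*\omega(D)\to W\to\mathbb E^\vee\to0.\tag{8}$$
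Hence $W$ is locally free of rank $(g+b-1)+g$ and commutes with base change.

Let $\varphi$ be the connecting map of the exact sequence of complexes
$$0\to\mathcal A\to[\mathcal O(D-q)\to\omega(D)]\to\mathcal O(D)/\mathcal O\to0.$$
The long exact sequence gives the first property.

Filtering by pole order gives
$$c(P)=\prod_i\prod_{k=1}^{\beta_i}(1-k\psi_i).$$
In the same way, the exact sequence $0\to\mathbb E\to\pi_*\omega(D)\to\pi_*(\omega(D)/\omega)\to\mathcal O\to0$ gives
$$c(\pi_*\omega(D))=c(\mathbb E)\prod_i\prod_{k=0}^{\beta_i-1}(1-k\psi_i).$$
Combined with (8), these give the second property. ∎

Let $\widehat Z=\{\varphi=0\}$ inside the total space of $P$. It parametrizes points of $Y$ together with a solution $f$ of $df=f\eta$. Its projectivization $Z$ lies in the bundle of lines $\rho\colon\mathbb P(P)\to Y$, and is the zero locus of a section of $W\otimes\mathcal O(1)$.

The localized top Chern class of this section [Fu, §14.1] is a class $[Z]^{\mathrm{vir}}$ on the proper stack $Z$. Its dimension is
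$$(4g-2+n)+(b-1)-(2g+b-1)=r-1.$$
Put $h=c_1(\mathcal O(1))$. Since $\rho_*\sum_jh^j=1/c(P)$, Lemma 5.1 gives
$$\int_{[Z]^{\mathrm{vir}}}h^{r-1}=\int_{\mathbb P(P)}h^{r-1}\sum_ic_i(W)\,h^{2g+b-1-i}=\int_Y\Theta.\tag{9}$$

### 5.3. The branch map

On a smooth cover, the branch points other than $0$ and $\infty$ are the values of $f$ at the zeros of $\eta=df/f$. We extend this description to all of $\widehat Z$.

On the universal curve over $\widehat Z$, consider the complex
$$\mathcal K=[(\omega^{\log})^{-1}\xrightarrow{\ \eta\ }\mathcal O]$$
in degrees $-1$ and $0$. It is exact near the markings, because all residues of $\eta$ are nonzero. So the perfect complex $R\pi_*\mathcal K$ can be computed on the complement of the markings, where $f$ is regular. Thus $f$ acts on $R\pi_*\mathcal K$. Define
$$\sigma_k=\operatorname{tr}(f^k\mid R\pi_*\mathcal K),\qquad 1\le k\le r.$$
These are regular functions on $\widehat Z$, compatible with base change. The function $\sigma_k$ is homogeneous of degree $k$ in $f$. Identifying $\operatorname{Sym}^r\mathbb A^1$ with $\mathbb A^r$ by power sums, we obtain a $\mathbb G_m$-equivariant morphism
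$$\mathrm{br}=(\sigma_1,\dots,\sigma_r)\colon\widehat Z\to\operatorname{Sym}^r\mathbb A^1.$$

Fix a closed point of $\widehat Z$, and let $V_\alpha$ be the connected components of the zero set of $\eta$. Each $V_\alpha$ is proper and misses the markings, so $f$ takes a single value $f_\alpha$ on it.

**Lemma 5.2.** *At this point $\mathrm{br}=\sum_\alpha m_\alpha[f_\alpha]$, where the $m_\alpha$ are positive integers. If $m_\alpha=1$, then $V_\alpha$ is a single smooth point of $C$ and a simple zero of $\eta$.*

*Proof.* The complex $R\Gamma(\mathcal K)$ is a direct sum of contributions from the $V_\alpha$. Let $m_\alpha$ be the Euler characteristic of the summand at $V_\alpha$. The function $f-f_\alpha$ acts nilpotently on its cohomology. Hence
$$\sigma_k=\sum_\alpha m_\alpha f_\alpha^k,\qquad \sum_\alpha m_\alpha=\deg\omega^{\log}=r.$$

Let $\nu\colon\widetilde C\to C$ be the normalization. The sheaf $\nu_*\mathcal O/\mathcal O$ has finite length, so its tensor product with $\mathcal K$ has Euler characteristic zero at each point. We may therefore compute $m_\alpha$ on $\widetilde C$:
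$$m_\alpha=\sum_{B\subset V_\alpha}\deg\omega^{\log}|_B+\sum_z\operatorname{ord}_z(\nu^*\eta).$$
Here $B$ runs over the components of $C$ contained in $V_\alpha$. The point $z$ runs over the points of $\nu^{-1}(V_\alpha)$ on the remaining components, and $\nu^*\eta$ is viewed as a section of $\nu^*\omega^{\log}$.

All terms are positive. If $V_\alpha$ is a singular point, it is a node by (N), and there are two terms. If $V_\alpha$ contains a component, then both sums are nonempty, because $C$ is connected and $V_\alpha\ne C$. The lemma follows. ∎

**Lemma 5.3.** *If $f\ne0$, then some $f_\alpha$ is nonzero.*

*Proof.* Choose a component $B$ on which $f$ is not identically zero. By ampleness $\eta$ has a zero $z\in B$. The point $z$ is not a marking, and $C$ is nodal at $z$. So $\eta$ is a holomorphic form on each branch of $B$ at $z$. On such a branch $\eta=df/f$, and hence $f(z)\ne0$. ∎

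Let $\mathrm{Conf}\subset\operatorname{Sym}^r\mathbb A^1$ be the open set of $r$ distinct nonzero points. Let $\mathcal H\to\mathrm{Conf}$ be the Hurwitz stack of the covers counted by $H_g(\beta)$. By the Riemann existence theorem, this morphism is proper and étale of degree $H_g(\beta)$.

**Lemma 5.4.** *There is an isomorphism $\mathrm{br}^{-1}(\mathrm{Conf})\cong\mathcal H$ of stacks over $\mathrm{Conf}$.*

*Proof.* Take a closed point of $\mathrm{br}^{-1}(\mathrm{Conf})$. By Lemma 5.2, all zeros of $\eta$ are simple zeros at smooth points, and $f$ is nonzero at each of them. Every component contains such a zero. So $f$ does not vanish identically on any component, and $\eta=df/f$ on all of $\widetilde C$.

Suppose $z$ is a singular point of $C$. Since $f$ is regular at $z$, the form $\eta$ has at most a simple pole on each branch, with residue $\operatorname{ord}f\ge0$. The residues of a section of $\omega_C$ on the branches at $z$ sum to zero. So they all vanish, and $\eta$ lies in the proper submodule $(\nu_*\omega_{\widetilde C})_z\subsetneq\omega_{C,z}$. Thus $z$ is a zero of $\eta$, a contradiction. Hence $C$ is smooth.

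Now take a family in $\mathrm{br}^{-1}(\mathrm{Conf})$ over an arbitrary base. In a formal coordinate along $q$, write $f=\sum c_kz^k$ and $\eta=(b/z+\sum v_jz^j)\,dz$. The equation $df=f\eta$ reads
$$(k-b)c_k=\sum_{j<k}c_jv_{k-1-j}.$$
By induction $c_k=0$ for $k<b$. So $f$ is a section of $\mathcal O(D-bq)$. This line bundle has degree zero on the smooth connected fibres, and $f$ is nonzero on each fibre. Hence $f$ trivializes it.

Thus $f$ is a family of covers with divisor $bq-D$. Its ramification divisor away from the markings is the zero scheme of $\eta$. The $\sigma_k$ are therefore the power sums of its remaining branch points, and we obtain a family in $\mathcal H$. The inverse construction sends a family of covers $f$ to $(\eta,f)=(df/f,f)$. ∎

### 5.4. Conclusion

By Lemmas 5.2 and 5.3, the functions $\sigma_1,\dots,\sigma_r$ have no common zero with $f\ne0$. So $\mathrm{br}$ descends to a proper morphism
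$$\overline{\mathrm{br}}\colon Z\to\mathcal P=[(\mathbb A^r\setminus0)/\mathbb G_m]=\mathcal P(1,2,\dots,r),$$
with $\overline{\mathrm{br}}^*\mathcal O(1)=\mathcal O(1)$. The target is irreducible of dimension $r-1$. Hence $\overline{\mathrm{br}}_*[Z]^{\mathrm{vir}}=N[\mathcal P]$ for a rational number $N$.

We compute $N$ over the open substack $[\mathrm{Conf}/\mathbb G_m]$. By Lemma 5.4, its preimage is $[\mathcal H/\mathbb G_m]$. This stack is smooth of the expected dimension $r-1$. It lies over the locus of smooth curves, where $\mathbb P(P)$ is smooth. So $[Z]^{\mathrm{vir}}$ restricts to its fundamental class, and $N=H_g(\beta)$. Therefore
$$\int_{[Z]^{\mathrm{vir}}}h^{r-1}=H_g(\beta)\int_{\mathcal P}c_1(\mathcal O(1))^{r-1}=\frac{H_g(\beta)}{r!}.$$
Together with (7) and (9), this proves Theorem B. ∎

## 6. Consequences

Put $\mathsf S(t)=\sinh(t/2)/(t/2)$. By [GJV, Thm. 3.1],
$$H_g(\beta)=r!\,b^{r-1}\,[t^{2g}]\frac{\prod_i\mathsf S(\beta_it)}{\mathsf S(t)}.$$
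So Theorem B gives the polynomial identity
$$\int_{X_{g,n}}\frac{1-\Lambda_2+\dots+(-1)^g\Lambda_{2g}}{\prod_i(1-\beta_i\psi_i)}=b^{2g-3+n}\,[t^{2g}]\frac{\prod_i\mathsf S(\beta_it)}{\mathsf S(t)}.\tag{10}$$
This evaluates every integral of $\psi$-classes against one $\Lambda$-class. For example,
$$\int_{X_{g,1}}\psi_1^{4g-2}=\frac1{4^g(2g+1)!}.$$

**The $\lambda_g$ theorem.** The form $\eta$ is a section of $\mathbb E$ on $X_{g,n}$. By (N), it vanishes exactly on the zero section $\overline{\mathcal M}_{g,n}$, and it does so transversally. Writing $\lambda_g=c_g(\mathbb E)$, we have $\Lambda_{2g}=\lambda_g^2$. Hence
$$\Lambda_{2g}\cap[X_{g,n}]=\lambda_g\cap[\overline{\mathcal M}_{g,n}].$$
The part of (10) of lowest degree in $\beta$ is therefore
$$\int_{\overline{\mathcal M}_{g,n}}\frac{\lambda_g}{\prod_i(1-\beta_i\psi_i)}=b^{2g-3+n}\,[t^{2g}]\frac{t/2}{\sin(t/2)}.$$
This is the $\lambda_g$ theorem of Faber and Pandharipande [FP]. It explains geometrically the parallel with that theorem observed in [GJV].

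**Integrable hierarchies.** Define
$$F=\sum_{g,n}\frac1{n!}\sum_{k_1,\dots,k_n}t_{k_1}\cdots t_{k_n}\int_{X_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}.$$
By Theorem B, this is the series that Shadrin and Zvonkine defined from Hurwitz numbers. Their result [SZ, Thm. 2] now becomes a Witten–Kontsevich theorem for $X_{g,n}$: the series $\partial^2F/\partial t_0^2$ satisfies the Hirota equations of the KP hierarchy in the variables $T_i=t_{i-1}/(i-1)!$.

Likewise, Blot [Bl] identified the coefficients of the polynomials (10) with the $\epsilon=0$ part of the quantum Witten–Kontsevich series. That part is therefore a generating series of intersection numbers on $X_{g,n}$.

## 7. The Picard variety

*Proof of Proposition C.* Choose a smooth connected projective surface $S$ with a generically finite surjection to $\overline P$. After blowing up, the $j$-invariant is a morphism $j\colon S\to\mathbb P^1$.

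The preimage of $\mathrm{Pic}_{1,1}$ in $S$ is proper over $\mathbb A^1$ and dense in $j^{-1}(\mathbb A^1)$. It therefore equals $j^{-1}(\mathbb A^1)$. So a general fibre $G$ of $j$ satisfies $\psi_1\cdot G=0$.

Since $G^2=0$ and $G$ is not numerically trivial, the Hodge index theorem gives $\psi_1^2\le0$. On the other hand, $H_1(b)=(b^3-b)/12$, so (1) forces $\int\psi_1^2=1/24$. ∎

This does not conflict with $\int_{\overline{\mathcal M}_{1,2}}\psi_1^2=1/24$. On $\overline{\mathcal M}_{1,2}$, the class $\psi_1$ differs from the pulled-back class by the zero section, which meets $\mathrm{Pic}_{1,1}$.

As worded, (P1) does not require the Picard variety to be dense. For $g\ge1$ that wording can be met by adding a second component. Take a proper compactification $\overline J\to\overline{\mathcal M}_{g,1}$ of $\mathrm{Pic}_{g,1}$ and form
$$X_{g,n}\ \sqcup\ \big(\overline J\times_{\overline{\mathcal M}_{g,1}}\overline{\mathcal M}_{g,n}\big).$$
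On the second component, pull all classes back from $\overline{\mathcal M}_{g,n}$. It contributes zero to (1) for dimension reasons. This union satisfies (1) and (P1)–(P3) as stated, and (P4) up to the sign noted in the introduction.
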